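\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ed}{\operatorname{ed}}

\title{A Quadratic-Exponent Lower Bound for Computing Treedepth,\\ Even on Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{treedepth} of a graph is the minimum height of an elimination forest. Like treewidth and minimum fill-in, it can be computed by searching through minimal separators. Whether an $n$-vertex graph has treedepth at most $k$ can be decided in time $2^{O(k^2)}n$, and it has been open whether the quadratic exponent is necessary. We transform a CNF formula with $N$ variables and length $M$ into an equivalent treedepth instance with $k=O(\sqrt N\log(2+M/N))$, on a planar graph of maximum degree six with $2^{O(k)}$ vertices. Consequently, time $2^{o(k^2)}n^{O(1)}$ for treedepth gives a subexponential algorithm for $3$-SAT. Time $2^{O(k^{2-\varepsilon})}n^{O(1)}$ gives time $2^{N^{1-\Omega(1)}}$ for all CNF formulas of polynomial length. The same construction shows that treedepth is NP-hard on planar graphs, under Turing reductions.

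Our approach uses the fact that deleting one vertex of a path on $2^b$ vertices selects $b$ bits. We first build planar gadgets that read these bits from the two remaining subpaths. We then give every gadget a depth budget, chosen so that no budget can be lowered. This forces every elimination forest of height at most $k$ to begin by cutting each path exactly once.
\end{abstract}

\section{Introduction}\label{sec:introduction}

An \emph{elimination forest} of a graph $G$ is obtained by choosing one root in every connected component, deleting the roots, and continuing recursively in the components that remain. The \emph{treedepth} $\td(G)$ is the minimum number of levels in such a forest. For example, a path on seven vertices has treedepth three: its middle vertex is deleted first, then the middle vertices of the two halves, and then four isolated vertices. In sparse Cholesky factorization, the height of the elimination forest measures the number of parallel rounds~\cite{liu1990}. It is one of the classical costs of an elimination ordering, together with width and fill-in.

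A standard way to optimize these costs is to list the possible building blocks of a solution and combine them by dynamic programming. The blocks are potential maximal cliques for treewidth and minimum fill-in~\cite{bouchitte2001}, and minimal separators for treedepth~\cite{deogun1999}. When the width or height is bounded, only small blocks are needed. Korhonen~\cite{korhonen2020} lists the minimal separators of size at most $k$ with fixed-parameter delay, and Kenig~\cite{kenig2026} recently did so for potential maximal cliques. These lists can still have $n^{\Omega(k)}$ members. This leaves the question of how much of the search can be avoided when only one optimal decomposition is wanted. We study this question for treedepth.

Exhaustive search decides whether $\td(G)\le k$ in time $n^{O(k)}$. Reidl, Rossmanith, S\'anchez Villaamil, and Sikdar~\cite{reidl2014} gave an algorithm with running time $2^{O(k^2)}n$ in 2014. Nadara, Pilipczuk, and Smulewicz~\cite{nadara2022} obtained the same dependence on $k$ in polynomial space, and left open whether it can be improved to $2^{o(k^2)}$.

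\paragraph{Our results.}
We show that a treedepth instance with parameter $k$ can encode $\Theta(k^2)$ Boolean variables. The \emph{length} of a CNF formula is its number of literal occurrences.

\begin{theorem}[Main result]\label{thm:main}
Let $\varphi$ be a CNF formula with $N$ variables and length $M\ge\max\{N,2\}$. There is a deterministic algorithm that constructs an integer
\[
 k=\Theta\bigl(\sqrt N\,\log(2+M/N)\bigr)
\]
and a planar graph $G$ with maximum degree at most six and $2^{O(k)}$ vertices, such that $\varphi$ is satisfiable if and only if $\td(G)\le k$. Its running time is $M^{O(k)}$.
\end{theorem}

\begin{corollary}\label{cor:main}
Consider the problem of deciding whether an $n$-vertex planar graph of maximum degree at most six has treedepth at most $k$.
\begin{enumerate}
\item If it can be solved in time $2^{o(k^2)}n^{o(k)}$, then $3$-SAT with $m$ clauses can be solved in time $2^{o(m)}$.
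\item If it can be solved in time $2^{O(k^{2-\varepsilon})}n^{O(k^{1-\varepsilon})}$ for some $0<\varepsilon<1$, then satisfiability of CNF formulas with $N$ variables and length $N^{O(1)}$ can be decided in time $2^{O(N^{1-\varepsilon/2}\log^2N)}$.
\end{enumerate}
\end{corollary}

By part~1, both $2^{O(k^2)}n$ and $n^{O(k)}$ are optimal under the Exponential Time Hypothesis (ETH)~\cite{ipz2001}. We state the results as implications because recent work~\cite{gaspers2026} cites a subexponential algorithm for $3$-SAT, which we have not examined. If ETH fails, part~1 is no longer an obstacle. The conclusion of part~2, however, is much stronger than the failure of ETH. It allows clauses of any length and improves the exponent polynomially. For instance, it would solve Chromatic Number and Hamiltonian Cycle on $\nu$-vertex graphs in time $2^{O(\nu^{1-\varepsilon/3})}$, since both have CNF encodings of polynomial length with $O(\nu\log\nu)$ variables.

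A different choice of parameters gives hardness in the classical sense.

\begin{theorem}\label{thm:np}
Computing the treedepth of a planar graph of maximum degree at most six is NP-hard under polynomial-time Turing reductions.
\end{theorem}

Treedepth was known to be NP-hard on general graphs~\cite{pothen1988}, on bipartite and cobipartite graphs~\cite{bodlaender1998}, and on chordal graphs~\cite{dereniowski2006}. Bonnet, Neuen, and Soko\l{}owski~\cite{bonnet2025} showed that it has no polynomial-time approximation scheme unless $\mathrm{P}=\mathrm{NP}$, and that it requires time $2^{\Omega(n)}$ under ETH. The latter bound excludes time $2^{o(k)}n^{O(1)}$. We know of no published lower bound with a quadratic exponent, and of no published hardness proof for planar graphs. Our results concern exact treedepth only; they give no lower bound for approximating it, or for treewidth or minimum fill-in.

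\paragraph{Selecting many bits with one deletion.}
Deleting a vertex of a path on $2^b$ vertices leaves subpaths with $a$ and $2^b-1-a$ vertices. These two numbers have complementary binary representations. When a subpath hangs from another graph, each of its nonzero digits occupies one level of an optimal elimination forest. This behavior is familiar from the algorithms for ranking trees~\cite{iyer1988,schaffer1989}. We use it to make $b$ independent binary choices at a cost of one unit of depth: for each of $b$ levels, the deletion decides which end of the path must accommodate that level.

\paragraph{Reading the bits.}
We join planar gadgets by such paths, and associate with every variable a level and a cycle of gadgets. Each gadget can accommodate this level only once, so all choices along the cycle must point in the same direction. The direction is the value of the variable. A clause gadget has small treedepth precisely when one of its cycles points in the satisfying direction. Cycles for variables are standard in planar reductions~\cite{lichtenstein1982}. Here, many cycles share a single path, and two cycles with different levels can cross freely.

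\paragraph{Forcing the paths to be cut first.}
An elimination forest need not start by cutting the paths. It may delete vertices of the gadgets, or cut the paths in an order that leaves some gadgets with spare depth. We exclude both possibilities without determining the best order explicitly. We give each gadget a budget for the number of cuts above it, and lower the budgets until no further decrease is feasible. We then attach a structure that uses up all the remaining depth of each gadget. Any other deletion, made before the gadgets are separated, would yield a smaller feasible budget.

\paragraph{From formulas to grids.}
Finally, we spread the variables over $\sqrt N$ rows of a grid and evaluate the clauses along its columns, in the manner of grid tiling reductions~\cite{marx2007}. Every grid edge carries $O(\sqrt N)$ bits, but is realized by only two paths. Hence both the depth needed to separate the gadgets and the depth needed inside a gadget are about $\sqrt N$.

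\paragraph{Organization.}
Section~\ref{sec:preliminaries} contains definitions and basic facts. Section~\ref{sec:forcing} shows how to force the cuts. Section~\ref{sec:network} constructs the gadgets, and Section~\ref{sec:grid} distributes a formula over a grid. Section~\ref{sec:total} combines these steps and proves the results stated above.

\section{Preliminaries}\label{sec:preliminaries}

\paragraph{Treedepth.}
The empty graph has treedepth zero. The treedepth of a disconnected graph is the maximum over its components, and a connected graph satisfies
\[
 \td(G)=1+\min_{v\in V(G)}\td(G-v).
\]
Treedepth is monotone under taking subgraphs, and $\td(G)\le|Z|+\td(G-Z)$ for every $Z\subseteq V(G)$. Logarithms are binary.

A grid with at most $q$ rows and at most $q$ columns has treedepth at most $4q$: delete a middle row and a middle column, and apply induction. Repeatedly deleting middle columns then shows that a grid $\Gamma$ with $q$ rows and $c$ columns satisfies
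\begin{equation}\label{eq:grid}
 \td(\Gamma)\le q\lceil\log(1+c/q)\rceil+4q.
\end{equation}
By the planar separator theorem~\cite{lipton1979}, deleting a suitable set of at most $\sqrt{8n}$ vertices from an $n$-vertex planar graph leaves components with at most $2n/3$ vertices. Hence planar graphs have treedepth $O(\sqrt n)$.

\paragraph{Tails.}
For $j\ge1$, a \emph{$j$-tail} of a graph $F$ is a set $B\subseteq V(F)$ with a vertex $r\in B$ such that $\td(F[B])\ge j$, $\td(F[B]-r)\le j-1$, and no vertex of $B\setminus\{r\}$ has a neighbor outside $B$.

\begin{lemma}[Removing a tail]\label{lem:tail}
Let $F$ be connected and let $j\ge1$.
\begin{enumerate}
\item If $F$ has two disjoint subgraphs of treedepth at least $j$, then $\td(F)>j$.
\item If $B$ is a $j$-tail of $F$, then $\td(F)\le j$ if and only if $\td(F-B)\le j-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\td(F)\le j$, some vertex $v$ satisfies $\td(F-v)\le j-1$. This vertex belongs to every subgraph of treedepth at least $j$, which proves part~1 and the forward direction of part~2. For the reverse direction, $F-r$ is the disjoint union of $F[B]-r$ and $F-B$.
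\end{proof}

\paragraph{Tokens and chains.}
For each $j\ge1$, fix a connected planar graph $T_j$ with a root $r$ such that $\td(T_j)=j$ and $\td(T_j-r)=j-1$. We require that the root have degree at most two and all other vertices degree at most four. The complete binary tree with $j$ levels is one choice; Section~\ref{sec:np} uses another. A \emph{token of level $j$}, or \emph{$j$-token}, is a copy of $T_j$. A token \emph{hangs from} a vertex $s$ if its root is joined to $s$. In all our graphs, only the root of a token has neighbors outside it, so every $j$-token is a $j$-tail.

A \emph{chain} of level $h$ and length $a$ consists of $a$ disjoint $h$-tokens whose roots are joined into a path. The endpoints of this path are the \emph{ends} of the chain.

\begin{lemma}\label{lem:chain}
A chain of level $h$ and length $a\ge1$ has treedepth $h+\lfloor\log a\rfloor$.
\end{lemma}
\begin{proof}
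The case $a=1$ is immediate. For $a\ge2$, the chain contains two disjoint chains of length $\lfloor a/2\rfloor$. Deleting a middle root leaves chains of length at most $\lfloor a/2\rfloor$ and a graph of treedepth $h-1$. The claim follows by induction and Lemma~\ref{lem:tail}(1).
\end{proof}

\paragraph{Edge eliminations and budgets.}
Let $\Sigma$ be a loopless multigraph; we call its vertices \emph{nodes}. An \emph{edge elimination} deletes one edge from each component that has an edge, and continues recursively until all nodes are isolated. The \emph{load} of a node is the number of deletions made in components containing it. In particular, its load is at least its degree. A \emph{budget} is a function $D\colon V(\Sigma)\to\mathbb Z_{\ge0}$. It is \emph{feasible} if some edge elimination gives every node $u$ load at most $D(u)$. It is \emph{minimal} if it is feasible and no other feasible budget is pointwise at most $D$.

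Let $\ed(\Sigma)$ be the least value of a feasible constant budget; this is the edge ranking number of $\Sigma$. For every edge set $A$, we have
\begin{equation}\label{eq:ed}
 \ed(\Sigma)\le|A|+\ed(\Sigma-A).
\end{equation}
Deleting all edges at one node at a time shows that $\ed(\Sigma)\le\Delta\cdot\td(\Sigma)$ when $\Sigma$ has maximum degree $\Delta$.

\begin{lemma}\label{lem:budget}
If $\ed(\Sigma)\le\delta$, a minimal budget $D\le\delta$ can be found with polynomially many feasibility tests in $\delta$ and $|V(\Sigma)|$. Each test can be performed in time $(|V(\Sigma)|+|E(\Sigma)|)^{O(\delta+1)}$.
\end{lemma}
\begin{proof}
Start with the constant budget $\delta$, and decrease one entry by one as long as this is possible without losing feasibility. Since increasing entries preserves feasibility, the result is minimal. To test a budget, treat the components separately. In a component with an edge, subtract one from all entries, reject if an entry becomes negative, and otherwise try deleting each edge. The recursion has depth at most $\delta+1$.
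\end{proof}

\paragraph{Formulas.}
We assume without loss of generality that clauses are nonempty and that no clause contains a variable twice.

\section{Forcing one cut in every chain}\label{sec:forcing}

A \emph{chain system} consists of a loopless multigraph $\Sigma$ without isolated nodes, called its \emph{skeleton}, and the following pairwise disjoint graphs: a connected \emph{gadget} $X_u$ for every node $u$, and a chain $P_e$ of length at least two for every edge $e$. For $e=uv$, one end of $P_e$ is joined to a vertex of $X_u$ and the other to a vertex of $X_v$. Let $H$ be the resulting graph. Every end joined to $X_u$ is also assigned two vertices of $X_u$, called its \emph{guides}; all guides are distinct.

Form a multigraph $H^+$ from $H$ by adding an edge from every end to each of its guides and, for every node $u$, an \emph{apex} adjacent to all guides in $X_u$. The system is \emph{planar} if $H^+$ is planar.

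A \emph{cut} consists of one vertex from the path of each chain. After deleting a cut from $H$, the component containing $X_u$ is the \emph{piece} $F_u$. The cut is \emph{$t$-good} if $\td(F_u)\le t$ for every $u$. The next theorem reduces the existence of a good cut to a single treedepth question.

\begin{theorem}[Forcing a cut]\label{thm:forcing}
Consider a planar chain system and integers $\delta\ge1$ and $t\ge32\delta$ such that $\ed(\Sigma)\le\delta$ and all chains have level at most $t$. Put $k=t+6\delta+2$. For every budget $D\le\delta$, there is a planar graph $G_D$ with the following properties.
\begin{enumerate}
\item If $D$ is feasible and a $t$-good cut exists, then $\td(G_D)\le k$.
\item If $\td(G_D)\le k$, then $D$ is feasible.
\item If $\td(G_D)\le k$ and $D$ is minimal, then a $t$-good cut exists.
\end{enumerate}
Given the system, $D$, and $T_1,\ldots,T_k$, the graph $G_D$ can be constructed in polynomial time.
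\end{theorem}

\subsection{Adding gates and anchors}

We obtain $G_D$ from $H^+$ by the following changes at each node $u$. Write $d$ for the degree of $u$ in $\Sigma$, and note that $1\le d\le\delta$.

First, subdivide each of the $4d$ edges of $E(H^+)\setminus E(H)$ incident with the guides in $X_u$. The subdividing vertices are \emph{gates}. Make them the roots of tokens with the distinct levels $t+1,\ldots,t+4d$, giving level $t+1$ to a gate adjacent to the apex.

Second, create one token of each level from $t+4d+1$ to $k-D(u)$. These tokens are the \emph{anchors} of $u$. Their number is
\[
 6\delta+2-D(u)-4d\ \ge\ \delta+2.
\]

Third, replace the apex by a grid $W_u$ with $\delta+2$ rows. It has one column for each of the $2d$ gates adjacent to the apex and one column for each anchor. Join each of these gates, and the root of each anchor, to the top vertex of its own column. We order the gates' columns as the gates appeared around the apex, so planarity is preserved. The grid has at most $8\delta$ rows and at most $8\delta$ columns, and hence $\td(W_u)\le32\delta\le t$.

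Given a cut, let $C_u$ be the component containing $X_u$ after the cut is deleted from $G_D$. It consists of $F_u$, $W_u$, and the gate tokens and anchors of $u$.

\begin{lemma}\label{lem:single}
We have $\td(C_u)\le k-D(u)$ if and only if $\td(F_u)\le t$.
\end{lemma}
\begin{proof}
The anchors and gate tokens contain exactly one token of each level from $k-D(u)$ down to $t+1$. Remove them in this order. Before each removal the graph is connected, because every gate is adjacent to $X_u$ and the gate of level $t+1$ joins $X_u$ to $W_u$. At the end, the disjoint union of $F_u$ and $W_u$ remains. Apply Lemma~\ref{lem:tail}(2) to each removal, and use $\td(W_u)\le t$.
\end{proof}

\subsection{Correctness of the construction}

\begin{proof}[Proof of Theorem~\ref{thm:forcing}]
Planarity and the running time follow from the construction.

For part~1, fix a $t$-good cut and an edge elimination with loads at most $D$. Whenever the elimination deletes $e$, delete the cut vertex of $P_e$ from $G_D$. The component $C_u$ is reached after at most $D(u)$ deletions, and has treedepth at most $k-D(u)$ by Lemma~\ref{lem:single}. The only other final components are parts of tokens whose roots were deleted. They are reached after at most $\delta$ deletions and have treedepth less than $t$. Thus $\td(G_D)\le k$.

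For parts~2 and~3, assume that $\td(G_D)\le k$. We extract an edge elimination of $\Sigma$.

\paragraph{Tracks and broken edges.}
Each end at $u$ has two \emph{tracks}, one for each guide. A track is the path formed by the gate between the end and the guide, the guide, the other gate at this guide, and the column of that gate. All tracks and chain paths are pairwise disjoint. A vertex set $Z$ \emph{breaks} an edge $e$ if it meets the path of $P_e$ or meets both tracks at one end of $P_e$.

Let $Q_u$ be the union of the anchors of $u$ and their columns. It is disjoint from all tracks and chain paths. Let $A_u\supseteq Q_u$ be the union of $X_u$, $W_u$, and the gate tokens and anchors of $u$. The sets $A_u$ are pairwise disjoint.

If $|Z\cap A_u|\le\delta+1$, then $Z$ avoids some row and some column of $W_u$. The union $W_u^Z$ of all rows and columns avoiding $Z$ is then connected. If this size bound holds at both $u$ and $v$, and $Z$ does not break $e=uv$, then $W_u^Z$ and $W_v^Z$ are connected in $G_D-Z$ through two tracks and the path of $P_e$.

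\paragraph{Following an optimal elimination.}
A \emph{state} is a pair $(\Sigma',Z)$ satisfying the following conditions.
\begin{enumerate}
\item[(i)] $\Sigma'$ is a connected subgraph of $\Sigma$, and $Z$ breaks none of its edges.
\item[(ii)] $|Z\cap A_u|\le\delta+1$ for every node $u$ of $\Sigma'$.
\item[(iii)] The component $C$ of $G_D-Z$ that contains all sets $W_u^Z$, $u\in V(\Sigma')$, has treedepth at most $k-|Z|$.
\end{enumerate}
Conditions (i) and (ii) ensure that $C$ is well defined. We claim that every state satisfies
\begin{equation}\label{eq:foreign}
 |Z\setminus Q_u|\le D(u)\qquad\text{for all }u\in V(\Sigma').
\end{equation}
Indeed, let $i=|Z\cap Q_u|\le\delta+1$. Among the $i+1$ highest anchors of $u$, there is one such that $Z$ avoids both the anchor and its column. This anchor lies in $C$ and has level at least $k-D(u)-i$. Hence $k-D(u)-i\le k-|Z|$, which is~\eqref{eq:foreign}.

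Start with the state $(\Sigma',\emptyset)$ for every component $\Sigma'$ of $\Sigma$. In a state where $\Sigma'$ has at least two nodes, choose $z\in V(C)$ with $\td(C-z)\le k-|Z|-1$, and put $Z'=Z\cup\{z\}$. The set $Z'$ breaks at most one edge of $\Sigma'$. If it breaks an edge $e$, call the step \emph{productive}, and continue with $(\Sigma'',Z')$ for every component $\Sigma''$ of $\Sigma'-e$. Otherwise, call the step \emph{idle}, and continue with $(\Sigma',Z')$.

The new pairs are states. Condition (i) is immediate. For (ii), let $u$ be a node of $\Sigma'$ and choose another node $v$ of $\Sigma'$. By~\eqref{eq:foreign},
\[
 |Z'\cap A_u|\le1+|Z\setminus Q_v|\le\delta+1.
\]
For (iii), we have $W_u^{Z'}\subseteq W_u^Z$, so the new component is contained in $C-z$. Since (iii) implies $|Z|<k$, the process terminates. Every node $u$ ends in a state $(\{u\},Z_u)$.

The productive steps form an edge elimination of $\Sigma$; let $L(u)$ be the load of $u$. A productive step selects a vertex of a track or chain path, which lies outside $Q_u$. Therefore
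\begin{equation}\label{eq:load}
 L(u)\le|Z_u\setminus Q_u|\le D(u).
\end{equation}
This proves part~2.

\paragraph{Using minimality.}
Suppose now that $D$ is minimal. Since $L$ is feasible, equality holds throughout~\eqref{eq:load} for every $u$. It follows that no step is idle. Indeed, the vertex selected in an idle step lies outside $Q_u$ for at least one of the two or more current nodes $u$, and the first inequality in~\eqref{eq:load} would be strict for this node.

Moreover, no step selects a vertex of a track. If such a step broke $e$, an earlier step on the same branch would have selected a vertex of the other track at the same end. That step broke neither $e$ nor any other edge, so it was idle.

Thus every step selects a vertex on the path of the edge it deletes, and the selected vertices form a cut. The set $Z_u$ is contained in this cut and includes the cut vertices of all edges at $u$. Hence the component in the final state of $u$ is $C_u$, and $|Z_u|=D(u)$. Condition (iii) and Lemma~\ref{lem:single} give $\td(F_u)\le t$. This proves part~3.
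\end{proof}

\section{Encoding a network of formulas by chains}\label{sec:network}

A \emph{network of width $b$} consists of a plane graph $\Gamma$ of maximum degree at most four, a set of at most $b$ variables on each edge, and a set of at most $b$ clauses at each vertex. Different edges have disjoint sets of variables. A clause at $v$ has at most three literals and uses only variables on edges incident with $v$. The network is \emph{satisfiable} if one assignment satisfies all its clauses.

\begin{theorem}[Encoding a network]\label{thm:network}
Given a network of width $b\ge1$ and an integer $\tau\ge\td(\Gamma)$, we can construct a planar chain system and integers $\delta,t=\Theta(b+\tau)$ that satisfy the hypotheses of Theorem~\ref{thm:forcing}, such that the network is satisfiable if and only if a $t$-good cut exists. The corresponding graphs $G_D$ have maximum degree at most six. The running time is polynomial in $|V(\Gamma)|$, $\tau$, $2^b$, and the sizes of $T_1,\ldots,T_t$.
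\end{theorem}

We set
\[
 \delta=8\tau+c_0b,\qquad \beta=32\delta,\qquad t=\beta+1+14b,
\]
where $c_0\ge1$ is the absolute integer constant of Lemma~\ref{lem:skeleton}.

Color the edges of $\Gamma$ greedily with $0,\ldots,6$ so that incident edges have different colors. An edge $e$ of color $\gamma$ owns the $2b$ consecutive levels starting at $h_e=\beta+2+2b\gamma$. Give its variables distinct levels among $h_e,h_e+2,\ldots,h_e+2b-2$. For each remaining level owned by $e$, add a variable that occurs in no clause. Write $p_x$ for the level of $x$. The variables on the edges at any vertex now have distinct levels, and the levels of two variables in a common clause differ by at least two. A variable occurring in a clause satisfies $\beta+2\le p_x\le t-1$.

\subsection{Drawing the skeleton}

Replace each vertex $v$ of $\Gamma$ by a disc, and fix a smaller concentric disc inside it. Divide the annulus into sectors, one for each edge at $v$, in the order of the embedding. For each variable of an incident edge, mark a point on the inner circle in the sector of that edge. Place a \emph{clause node} for each clause at $v$ in the inner disc, in general position.

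The straight segments from the point of $x$ to the nodes of the clauses containing $x$ form a star. Draw a simple curve that starts on the inner circle just to the left of this point, closely follows the contour of the star while passing through its leaves, and ends just to the right of the point. If $x$ occurs in no clause at $v$, the curve is a short arc. There are at most $3b$ segments, so the curves have $O(b^2)$ crossings, each between different variables. At a clause node, the two arcs of each variable are consecutive in the cyclic order.

View each sector as a rectangle with the endpoints of its curves on the lower side. Put two nodes, called \emph{ports}, on the upper side. Join the left endpoint of each curve to the left port, and the right endpoint to the right port, by straight segments. This creates $O(b^2)$ further crossings, and the two segments of one variable do not cross.

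Place a node at every crossing. The nodes and arcs in the disc of $v$ form the \emph{cell} of $v$, and its edges are called \emph{bit edges}. Finally, for each edge $e=vv'$ of $\Gamma$, join its two ports at $v$ to its two ports at $v'$ by two disjoint \emph{word edges} running along $e$. The result is a plane multigraph $\Sigma$, computable in polynomial time.

For each variable $x$ on $e$, its two curves and the two word edges of $e$ form a cycle of $\Sigma$, the \emph{ring} of $x$. We give the ring level $p_x$ and fix an orientation of it. Every bit edge lies on one ring, and every word edge lies on $2b$ rings. Rings through a common node have distinct levels.

\begin{lemma}\label{lem:skeleton}
There is an absolute constant $c_0$ such that $\ed(\Sigma)\le8\td(\Gamma)+c_0b$.
\end{lemma}
\begin{proof}
A cell has at most eight ports, each incident with $2b$ bit edges. After these edges are deleted, the cell is planar, has $O(b^2)$ nodes, and has maximum degree at most six. Its treedepth is $O(b)$, so by~\eqref{eq:ed} every cell has edge ranking number at most $c_0b$ for a suitable constant $c_0$. Now follow an optimal elimination forest of $\Gamma$. When it deletes $v$, delete the at most eight remaining word edges at the cell of $v$. This separates the cell from all the others. The bound follows from~\eqref{eq:ed} by induction on the height of the forest.
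\end{proof}

\subsection{Chains and gadgets}

A bit edge on the ring of $x$ receives a chain of level $p_x$ and length two. A word edge along $e$ receives a chain of level $h_e$ and length $2^{2b}$. In both cases, a chain of level $h$ and length $2^\ell$ lies on exactly one ring of each level $h,\ldots,h+\ell-1$.

A cut leaves $a$ tokens of such a chain on one side and $2^\ell-1-a$ on the other. For $0\le i<\ell$, we say that the edge \emph{delivers level $h+i$} to the endpoint whose number of tokens has binary digit $1$ at position $i$. Each of these levels is delivered to exactly one endpoint. Since $a$ can be any integer from $0$ to $2^\ell-1$, every choice of deliveries is realized by a cut.

Each gadget is a path, called its \emph{spine}, with tokens hanging from it. The spine starts with one vertex for each level in $\{\beta+1,\ldots,t\}$ that is not \emph{reserved} at the node. A token of that level, called a \emph{filler}, hangs from this vertex. The reserved levels and the rest of the spine depend on the type of the node.

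\paragraph{Ports and crossings.}
The reserved levels are those of the rings through the node. The spine continues with two vertices for each incident edge, in the cyclic order of the embedding. They are the guides of the corresponding end, which is joined to the first of them.

\paragraph{Clause nodes.}
For each variable $x$ of the clause, reserve $p_x$ and $p_x+1$. The ring of $x$ has two edges at the node. Its \emph{literal edge} is the entering edge if $x$ occurs positively, and the leaving edge otherwise. The other is its \emph{opposite edge}.

The spine continues with one \emph{segment} for each variable, in increasing order of level. The segment of $x$ is a path $s_1s_2s_3s_4$, inserted in either direction, with the following attachments.
\begin{itemize}
\item A $p_x$-token $Y_1$ hangs from $s_1$, and a $p_x$-token $Y_4$ hangs from $s_4$.
\item The end of the opposite edge is joined to the root of $Y_1$ and has guides $s_1,s_2$.
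\item The end of the literal edge is joined to $s_3$ and has guides $s_3,s_4$.
\end{itemize}
The spine ends with one further vertex, from which a $(\beta+1)$-token hangs. We call it the \emph{final token}. Level $\beta+1$ is never reserved, so the gadget also has a filler of this level.

\paragraph{Planarity and degrees.}
Replace each node of $\Sigma$ by a small disc. Draw its spine horizontally, with the chain ends above it and the apex below it. At a port or crossing, the order of the ends agrees with the embedding by construction. At a clause node, there are at most three pairs of consecutive edges. We can therefore start at one pair and proceed clockwise or counterclockwise so that their levels increase. We insert each segment in the direction that matches the order of its two edges. Thus $H^+$ is planar.

A spine has at most $2\delta+14b+2\le\beta$ vertices, so its treedepth is at most $\beta$. In $G_D$, a chain end has at most two neighbors in its token, one on its path, one in a gadget, and two gates. A spine vertex has at most two neighbors on the spine, two gates, and one other neighbor. All remaining vertices have degree at most four. Hence the maximum degree is at most six.

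\subsection{The treedepth of a piece}

Fix a cut. We call a ring \emph{balanced at $u$} if exactly one of its two edges at $u$ delivers the level of the ring to $u$.

\begin{lemma}\label{lem:piece}
Let $u$ be a node of $\Sigma$.
\begin{enumerate}
\item Let $p$ be the level of a ring through $u$. If $\td(F_u)\le t$ and all rings through $u$ of level greater than $p$ are balanced at $u$, then $p$ is delivered to $u$ at most once.
\item Suppose that all rings through $u$ are balanced at $u$. If $u$ is a port or crossing, then $\td(F_u)\le t$. If $u$ is a clause node, then $\td(F_u)\le t$ if and only if some literal edge delivers to $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
We process the levels from $t$ downward. On reaching level $j$, we have a connected induced subgraph $F$ of $F_u$ such that
\begin{equation}\label{eq:peel}
 \td(F_u)\le t\quad\Longleftrightarrow\quad\td(F)\le j.
\end{equation}
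Initially $F=F_u$. By Lemma~\ref{lem:tail}(2), we can pass to level $j-1$ by removing a $j$-tail that leaves $F$ connected. At a level that is not reserved, we remove its filler. It remains to treat the reserved levels.

\paragraph{Ports and crossings.}
Suppose that an incident chain of level $h$ and length $2^\ell$ leaves $a$ tokens in $F_u$. We maintain that, on reaching level $h+i$ with $0\le i<\ell$, exactly the $a\bmod2^{i+1}$ tokens nearest to the spine remain. If the edge delivers $h+i$ to $u$, the farthest $2^i$ of these tokens form an $(h+i)$-tail. To see this, take as $r$ the root nearest to the spine among them, and apply Lemma~\ref{lem:chain}. Removing this tail leaves $a\bmod2^i$ tokens, as required. If the edge does not deliver $h+i$ to $u$, this is already their number.

If the ring of level $j$ is balanced at $u$, we remove the one tail delivered at this level and continue. If $j$ is delivered twice, then $F$ has two disjoint $j$-tails, and $\td(F_u)>t$ by Lemma~\ref{lem:tail}(1) and~\eqref{eq:peel}. This proves part~1. If all rings are balanced, only the spine remains at level $\beta$, which proves part~2.

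\paragraph{Clause nodes.}
We maintain that $F$ consists of the following parts: an initial subpath of the spine that includes all filler positions and all segments of unprocessed variables; the unprocessed fillers; the hanging and delivered tokens of the unprocessed variables; and the final token, if and only if no literal edge of a processed variable delivers to $u$.

Suppose that we reach level $p+1$, where $p=p_x$ for a variable $x$ of the clause. All other unprocessed variables have smaller levels, so their segments precede that of $x$ on the spine. We consider three cases.

\emph{Both edges deliver.}
The token $Y_1$ and the token of the opposite edge form a connected subgraph. So do $Y_4$, $s_4$, $s_3$, and the token of the literal edge. These subgraphs are disjoint, and each contains two disjoint $p$-tokens. Applying Lemma~\ref{lem:tail}(1) twice gives $\td(F)>p+1$, and hence $\td(F_u)>t$.

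\emph{Only the opposite edge delivers.}
Its token and $Y_1$ together form a $(p+1)$-tail, with $r$ the root of $Y_1$. Remove this tail, and then remove the $p$-tail $Y_4$. The spine is unchanged.

\emph{Only the literal edge delivers.}
Let $B$ consist of $s_3$, the delivered token, and the part of the spine beyond $s_3$ with its remaining tokens. Exactly one of $Y_1,Y_4$ belongs to $B$. Thus $F[B]$ is connected and contains two disjoint $p$-tokens, so $\td(F[B])\ge p+1$.

The graph $F[B]-s_3$ has two components. One is the delivered token. The other is a subpath of the spine with a hanging $p$-token and possibly the final token. Without the $p$-token, this component has treedepth at most $\beta+1\le p-1$; with it, the treedepth is at most $p$, by Lemma~\ref{lem:tail}(2). Hence $B$ is a $(p+1)$-tail with $r=s_3$. Remove $B$, and then remove the remaining one of $Y_1,Y_4$, which is a $p$-tail. The final token is now absent.

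The last two cases preserve the invariant, and the first case proves part~1. If all rings are balanced, we reach level $\beta+1$. If no literal edge delivers, then $F$ contains both the final token and the filler of level $\beta+1$, so $\td(F)>\beta+1$. Otherwise, removing that filler leaves a subpath of the spine, and $\td(F)\le\beta+1$. This proves part~2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
We have checked planarity and the degree bound, and Lemma~\ref{lem:skeleton} gives $\ed(\Sigma)\le\delta$. The remaining hypotheses of Theorem~\ref{thm:forcing} and the running time follow from the construction.

Suppose that the network has a satisfying assignment. If $x$ is true, let every edge of its ring deliver $p_x$ forward along the ring; otherwise, let every edge deliver $p_x$ backward. These choices define a cut in which every ring is balanced at each of its nodes. A literal edge delivers to its clause node exactly when the literal is true. The cut is therefore $t$-good by Lemma~\ref{lem:piece}(2).

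Conversely, fix a $t$-good cut. We show, by downward induction on the level, that every ring is balanced at all its nodes. Consider a ring of level $p$. By induction and Lemma~\ref{lem:piece}(1), each of its nodes receives $p$ at most once. The ring has as many edges as nodes, and each edge delivers $p$ once. Hence each node receives $p$ exactly once.

It follows that the edges of a ring either all deliver forward or all deliver backward. Set its variable to true in the first case and to false in the second. By Lemma~\ref{lem:piece}(2), every clause has a true literal.
\end{proof}

\section{Distributing a formula over a grid}\label{sec:grid}

\begin{lemma}\label{lem:grid}
Given a CNF formula $\varphi$ with $N$ variables and length $M$, and an integer $g$ with $1\le g\le N$, we can construct in polynomial time a network of width $5g$ that is satisfiable if and only if $\varphi$ is. Its graph is a grid with $\lceil N/g\rceil+1$ rows and at most $2M/g+2$ columns.
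\end{lemma}
\begin{proof}
Partition the variables into $q=\lceil N/g\rceil$ groups of size at most $g$. Partition the clauses greedily into batches, starting a new batch whenever the next clause would raise the length of the current nonempty batch above $g$. Two consecutive batches have total length greater than $g$, so there are $c\le2M/g+1$ batches. Each batch is a single clause or has length at most $g$. In either case it has at most $g$ clauses, and at most $g$ literal occurrences from any one group.

Take the grid with $q+1$ rows and $c+1$ columns. For $i\le q$ and $j\le c$, put a copy $x_j$ of every variable $x$ of group $i$ on the edge from $(i,j)$ to $(i,j+1)$. If $j\ge2$, put at $(i,j)$ the two clauses expressing $x_{j-1}=x_j$.

For each clause $C$ of batch $j$ and each $i\le q$, put a variable $y_{C,i}$ on the edge from $(i,j)$ to $(i+1,j)$. Let $C_i$ be the disjunction of the literals of $C$ from group $i$, written with the copies $x_j$. Put the clause
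\begin{equation}\label{eq:running}
 \neg y_{C,i}\vee y_{C,i-1}\vee C_i
\end{equation}
at $(i,j)$, omitting $y_{C,0}$, and put the unit clause $y_{C,q}$ at $(q+1,j)$. If all literals of $C$ are false, these clauses force every $y_{C,i}$ to be false and cannot all hold. Otherwise, they are satisfied by setting $y_{C,i}=C_1\vee\cdots\vee C_i$. Thus satisfiability is preserved.

The clauses~\eqref{eq:running} at one vertex have total length at most $3g$. Split them into clauses of length at most three in the usual way, placing the auxiliary variables on the edge below the vertex. This produces at most $3g$ clauses and at most $3g$ auxiliary variables. Each vertex now has at most $5g$ clauses, and each edge has at most $4g$ variables.
\end{proof}

\section{The complete reduction and its running time}\label{sec:total}

Algorithm~\ref{alg:reduce} combines the three constructions. By Lemma~\ref{lem:grid} and Theorems~\ref{thm:network} and~\ref{thm:forcing}, it returns a planar graph of maximum degree at most six, whose treedepth is at most $k$ if and only if $\varphi$ is satisfiable. Our two theorems differ in the choice of $g$, the choice of tokens, and the implementation of the feasibility tests.

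\begin{algorithm}[htbp]
\caption{$\texttt{Encode}(\varphi,g)$}\label{alg:reduce}
\begin{algorithmic}[1]
\State Construct the network of Lemma~\ref{lem:grid}, with width $b=5g$
\State Let $\tau$ be the bound~\eqref{eq:grid} for $\lceil N/g\rceil+1$ rows and $\lfloor2M/g\rfloor+2$ columns
\State Construct the chain system and the integers $\delta,t$ of Theorem~\ref{thm:network}
\State Find a minimal budget $D\le\delta$ by Lemma~\ref{lem:budget}
\State \Return the graph $G_D$ of Theorem~\ref{thm:forcing} and $k=t+6\delta+2$
\end{algorithmic}
\end{algorithm}

\subsection{Dependence on the treedepth}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $g=\lceil\sqrt N\rceil$, and use complete binary trees as tokens. Then
\[
 b=\Theta(\sqrt N),\qquad \tau,\delta,k=\Theta\bigl(\sqrt N\log(2+M/N)\bigr).
\]
The skeleton has size $M^{O(1)}$, each chain has at most $2^{2b}$ tokens, and each token has fewer than $2^k$ vertices. Since $\log M=\log N+\log(M/N)=O(k)$, the output graph has $2^{O(k)}$ vertices. By Lemma~\ref{lem:budget}, finding $D$ takes time $M^{O(k)}$. All other steps take time $2^{O(k)}$.
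\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Discard variables that do not occur, so that $N\le M$. A $3$-CNF formula with $m$ clauses has $M\le3m$. Since $\log(2+x)=O(\sqrt x)$ for $x\ge1$, Theorem~\ref{thm:main} gives $k=O(\sqrt m)$ and $n=2^{O(\sqrt m)}$ in time $2^{O(\sqrt m\log m)}$. The algorithm assumed in part~1 then takes time $2^{o(m)}$.

If $M=N^{O(1)}$, we obtain $k=O(\sqrt N\log N)$ and $n=2^{O(k)}$ in time $2^{O(\sqrt N\log^2N)}$. The algorithm assumed in part~2 takes time $2^{O(k^{2-\varepsilon})}\le2^{O(N^{1-\varepsilon/2}\log^2N)}$.
\end{proof}

\subsection{NP-hardness on planar graphs}\label{sec:np}

With $g=1$, all chains have constant length. Two steps still take more than polynomial time: building binary trees of large height, and testing budgets. Both can be replaced by treedepth queries.

\begin{proof}[Proof of Theorem~\ref{thm:np}]
We decide CNF satisfiability in polynomial time, given an oracle for the treedepth of planar graphs of maximum degree at most six. Run Algorithm~\ref{alg:reduce} with $g=1$. Then $b=5$, and $\tau$, $\delta$, $t$, and $k$ are polynomial in $M$.

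To construct $T_j$, start with the $j\times j$ grid. Its treedepth is at least $j$, since its treewidth is at least $j-1$ and treedepth exceeds treewidth. Using the oracle, delete vertices as long as the treedepth can be kept at least $j$. The final graph $T$ satisfies $\td(T)\ge j$ and $\td(T-r)\le j-1$ for every vertex $r$. It is therefore connected, with $\td(T)=j$ and $\td(T-r)=j-1$. Choose as its root the leftmost vertex of its highest nonempty row, which has degree at most two. This gives a valid token with at most $j^2$ vertices.

To test a budget $D\le\delta$, let $H$ be the graph of the chain system and put $t'=\max\{t,|V(H)|\}$. Every cut is $t'$-good. Apply Theorem~\ref{thm:forcing} to the same system with $t'$ in place of $t$. By parts~1 and~2, the resulting graph has treedepth at most $t'+6\delta+2$ if and only if $D$ is feasible. This graph is planar, has maximum degree at most six, and has polynomial size, so one query decides feasibility.

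Thus Algorithm~\ref{alg:reduce} runs in polynomial time with the oracle. A final query on its output decides whether $\varphi$ is satisfiable.
\end{proof}

\end{document}
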